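# Stable sliding phases and criticality without tuning in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we construct a non-empty open set of translation-invariant finite-range interactions on $\mathbb Z^d$, with a finite spin space, all of which are critical. No internal symmetry and no hard constraint is imposed. In every ergodic Gibbs measure, correlations decay exponentially across a family of parallel planes, while an explicit observable has correlations of exact order $|x|^{-2}$ along an axis of these planes. This gives a sliding phase, of the kind predicted by O'Hern, Lubensky and Toner, that is stable under arbitrary small perturbations. In particular, exponential decay of correlations is not a dense property.

## 1 Introduction

Power-law correlations in short-range lattice systems are usually explained by the tuning of a parameter, by a symmetry, or by a hard constraint. Classical examples of extended massless phases include Goldstone phases [9], the Berezinskii–Kosterlitz–Thouless phase [10], Coulomb phases [11] and interacting dimers [13]; see [2, 19, 20] for recent sharp results in the plane. None of these results permits an arbitrary perturbation of the interaction. The standard regimes which do permit one, such as high temperature [14] and the Pirogov–Sinai regime [22], have exponential decay. One may therefore ask whether, for a finite spin space, criticality can always be removed by a small finite-range perturbation.

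The physics literature suggests that it cannot. The candidates are floating phases in dimension two (see [24]) and emergent gauge fields in dimension four [8]. In dimension three a natural candidate is the *sliding phase* of [18], see also [7]: a stack of critical planes whose phases fail to lock to one another. Plamadeala, Mulligan and Nayak [23] observed, by power counting for quantum wires and their arrays, that lattices without short vectors make all locking terms and all vortices irrelevant at once. Our model is based on their observation. We know of no published proof that such a phase, or any other critical phase of a finite-state classical system in $d\ge3$, survives all small perturbations.

We write sites of $\mathbb Z^d=\mathbb Z^2\times\mathbb Z^{d-2}$ as $x=(x_\parallel,x_\perp)$, use the sup norm for distances, and call the planes $\{x_\perp=z\}$ *layers*. The forward gradient $\nabla=(\nabla_1,\nabla_2)$, the Laplacian $\Delta=-\nabla^*\nabla$ and $\operatorname{curl}m=\nabla_1m_2-\nabla_2m_1$ always act within layers.

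Let $\mathcal L\subset\mathbb R^n$ be a lattice with a fixed basis, let $|\cdot|_1$ be the $\ell^1$ norm of the coordinates in this basis, and let $q\in\mathbb N$. The spin at $x$ is a triple $(\theta_x,m_{x,1},m_{x,2})$. Here $\theta_x$ is a point of $q^{-1}\mathcal L$ in the half-open fundamental parallelepiped of $\mathcal L$, and $m_{x,i}\in\mathcal L$ satisfies $|m_{x,i}|\le q$. The spin space is finite and every configuration is allowed. The formal Hamiltonian is
$$H=\sum_x\Big(\tfrac12|(\nabla\theta+m)_x|^2+q\,|(\operatorname{curl}m)_x|_1\Big)+\sum_{U\text{ finite}}\Phi_U,\tag{1.1}$$
where $\Phi$ is an arbitrary real translation-invariant interaction, measured by
$$\|\Phi\|_\beta=\sum_{U\ni0}e^{\beta(|U|+\operatorname{diam}U)}\|\Phi_U\|_\infty .$$
Fix a unit vector $\mathsf e\in\mathbb R^n$ and let $\mathsf j=\mathsf e\cdot(\theta_{e_1}-\theta_0+m_{0,1})$. We write $\tau_xf$ for the translate of $f$ to $x$.

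**Theorem 1.1** ($d\ge3$). *There exist $n,\mathcal L,q,k_0$ and $\beta,\varepsilon>0$ such that the following holds. If $\|\Phi\|_\beta<\varepsilon^2$, then every translation-ergodic Gibbs measure $\mu$ of (1.1) satisfies, for all local functions $f,g$ and all $x$,*
$$|\operatorname{cov}_\mu(f,\tau_xg)|\le C(f,g)\,(1+|x_\parallel|)^{-2}e^{-|x_\perp|},\tag{1.2}$$
*and, for all $k\ge k_0$,*
$$\frac1{4\pi k^2}\le-\operatorname{cov}_\mu(\mathsf j,\tau_{ke_1}\mathsf j)\le\frac1{\pi k^2}.\tag{1.3}$$
*The constants do not depend on $\Phi$ or $\mu$.*

The unperturbed interaction has range one, so we obtain:

**Corollary 1.2** ($d\ge3$). *There is a finite spin space such that, for every $R\ge1$, the space of translation-invariant interactions of range $R$ contains a non-empty open set on which no ergodic Gibbs measure has exponentially decaying correlations.*

*Remark 1.3.* (1) By (1.2) the measures are mixing. Thus (1.3) is not caused by periodic or quasi-periodic order.

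(2) The proof also identifies the leading term of the covariances on large tori, see Proposition 6.1. It is that of a Gaussian field whose energy is invariant under an independent shift of each layer. This is the sense in which the layers slide.

(3) The spin space is very large. We do not treat the one-component XY stacks of [18], and we do not prove uniqueness of the Gibbs measure.

The proof uses a renormalization group in the tradition of [4, 5], which rescales the layers but not the stacking direction. There are three difficulties.

First, vortices and symmetry-breaking terms occur together, so duality does not remove either. We keep the vortices in the Gaussian measure and remove them one pair at a time by an exact change of variables.

Second, a term extending over many layers does not become smaller by rescaling. We therefore obtain a separate gain from each layer, and discard the layers on which a term no longer depends.

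Third, gradient couplings between layers form an infinite family of marginal parameters. We control them by comparison with an exactly solvable model, an idea familiar from Luttinger liquids [3].

Section 2 introduces the Gaussian measures and Section 3 the polymer expansions. Section 4 performs one renormalization step, and Section 5 constructs the flow. Theorem 1.1 is proved in Section 6. The Gaussian estimates are deferred to Appendix A.

Parameters are chosen in the order $\mathcal L,\kappa,L,W,\beta,\varepsilon,q$, with $\kappa,\varepsilon$ small and $L,W,\beta,q$ large. Constants $c,C$ do not depend on $L$, constants $C_L$ may depend on $L$ and $W$, and $\Upsilon$ denotes a fixed power of $\log L$. All may change from line to line. None depends on the scale or the volume.

## 2 Preliminaries and vortices

Let $L$ be an integer, $\ell_j=100L^j$, $N=100\ell_J$ and $\Lambda=(\mathbb Z/N\mathbb Z)^d$. We write $B(x,s)$ for the square of radius $s$ around $x$ *in the layer of $x$*. For $X\subset\Lambda$, set $X^s=\bigcup_{x\in X}B(x,s)$ and $|X|_j=|X|/\ell_j^2$.

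**2.1. Covariances.** The following finite-range decomposition is obtained by the method of [1]. Its proof is in Appendix A.

**Lemma 2.1.** *There are positive semi-definite convolution kernels $\Gamma_j$, $j\geq0$, on $\mathbb Z^2$, of range at most $\ell_j/8$, such that with $\Gamma_{\le j}=\Gamma_0+\dots+\Gamma_j$ and $S_j=1+\Delta\Gamma_{\le j}$,*
$$\hat\Gamma_0\ge\gamma,\qquad\hat\Gamma_{\le j}\le C\ell_j^2,\qquad0<\hat S_j(k)\le C(1+\ell_j|k|)^{-20},\tag{2.1}$$
$$\Gamma_{j+1}(0)\ge c_0\log L,\qquad0\le\Gamma_{j+1}(0)-\Gamma_{j+1}(y)\le C\log(2+|y|/\ell_j).\tag{2.2}$$
*Here $\gamma,c_0,C>0$ are absolute constants.*

Let $\zeta_j:\Lambda\to\mathbb R^n$ be independent centered Gaussian fields, independent between layers and between components, with covariance $\Gamma_j$ within a layer.

We can now choose $\mathcal L$. By the Conway–Thompson theorem [17, Ch. II, Thm. 9.5], there are self-dual lattices in $\mathbb R^n$ whose minimal squared length is at least $(1+o(1))n/(2\pi e)$. Multiplying one of them by $\sqrt{2\pi}$, we fix $n$ and $\mathcal L$ such that
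$$\mathcal L=\{k:k\cdot\mathcal L\subset2\pi\mathbb Z\},\qquad|k|\ge b:=(24/c_0)^{1/2}\quad\text{for }k\in\mathcal L\setminus\{0\}.\tag{2.3}$$

**2.2. Gaussian measures with vortices.** A *configuration* is a pair $\Psi=(\theta,m)$ with $\theta:\Lambda\to\mathbb R^n$ and $m:\Lambda\to\mathcal L^2$, modulo $(\theta,m)\sim(\theta+k,m-\nabla k)$ for $k:\Lambda\to\mathcal L$. Configurations form an abelian group with Haar measure $d\Psi$. We write $\Psi+\zeta$ for $(\theta+\zeta,m)$.

Given a constant $\omega\in(\mathbb R^n)^2$, to be tuned later, set
$$\eta=\nabla\theta+m-\omega,\qquad v=\operatorname{curl}m,\qquad\eta_j=\eta-\operatorname{curl}^*\Gamma_{\le j}v.$$
A *vortex* is a site where $v\ne0$. For $j\ge-1$, with $\Gamma_{\le-1}=0$, let
$$\nu_j(d\Psi)\propto\exp\{-\tfrac12(\eta_j,S_j^{-1}\eta_j)\}\,d\Psi .$$
This is a product over layers, and we normalize each factor so that $\{v=0\}$ has mass one. All estimates below are uniform in $\omega$.

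**Lemma 2.2.** *For integrable $F$ and $m':\Lambda\to\mathcal L^2$, with $\sigma_j(m')=(-\Gamma_{\le j}\nabla^*m',m')$,*
$$\int F\,d\nu_j=\int e^{-\frac12(v,\Gamma_{j+1}v)}\,EF(\Psi+\zeta_{j+1})\,d\nu_{j+1},\tag{2.4}$$
$$\int F\,d\nu_j=\int F(\Psi+\sigma_j(m'))\,e^{-(m',\eta_j)-\frac12(m',S_jm')}\,d\nu_j.\tag{2.5}$$

*Proof.* Work in one layer and let $G_j=(-\Delta)^{-1}S_j$ on functions of mean zero. The Hodge decomposition $\eta=\nabla\phi+\operatorname{curl}^*(-\Delta)^{-1}v+p$, with $\phi$ of mean zero and $p$ constant, gives
$$\eta_j=\nabla\phi+\operatorname{curl}^*G_jv+p,\qquad(\eta_j,S_j^{-1}\eta_j)=(\phi,G_j^{-1}\phi)+(v,G_jv)+N^2|p|^2.\tag{2.6}$$
The connected components of the group are indexed by $(v,p)$. For given $v$, the constant $p$ ranges over a translate of $N^{-1}\mathcal L^2$. On each component, Haar measure is Lebesgue measure in $\phi$ times the uniform measure for the constant mode of $\theta$ modulo $\mathcal L$. Hence (2.4) follows from $G_j=G_{j+1}+\Gamma_{j+1}$.

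Since $\nabla\nabla^*+\operatorname{curl}^*\operatorname{curl}=-\Delta$, adding $\sigma_j(m')$ changes $\eta_j$ into $\eta_j+S_jm'$. Invariance of $d\Psi$ gives (2.5). ∎

**2.3. Large fields.** For a possibly complex vector field $\eta$, let
$$Q_j(X,\eta)=\sum_{x\in X}\sum_{|\alpha|\le4}\ell_j^{2|\alpha|}|\nabla^\alpha\eta_x|^2 .$$
The one-dimensional Sobolev inequality, applied in each direction of the layer, gives
$$\max_{B(x,\ell_j)}|\nabla^\alpha\eta|\le C\ell_j^{-1-|\alpha|}Q_j(B(x,\ell_j),\eta)^{1/2},\qquad|\alpha|\le2.\tag{2.7}$$

**Lemma 2.3.** *Let $\Gamma=\Gamma_{j+1}$, $\zeta=\zeta_{j+1}$ and $D\in\{\nabla,\operatorname{curl}^*\}$. For small $\kappa$, all $X$, all real $f$ and all complex $\eta$,*
$$Q_j(\Lambda,D\Gamma f)\le C(f,\Gamma f),\qquad Ee^{4\kappa Q_j(X,\nabla\zeta)}\le e^{|X|_j/4},\tag{2.8}$$
*with $C$ independent of $\kappa$, and*
$$e^{-\frac12(f,\Gamma f)}\,Ee^{\kappa Q_j(X,\eta+\operatorname{curl}^*\Gamma f+\nabla\zeta)}\le e^{|X|_j/4}\,e^{\kappa Q_{j+1}(X^{\ell_{j+1}},\eta)}.\tag{2.9}$$
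*Moreover, for a single layer $P$ and any $w$, integration over that layer gives*
$$\int1\{v=w\}\,e^{\kappa Q_J(P,\eta_J)}\,d\nu_J\le C.\tag{2.10}$$
*The corresponding integrals at the other scales are finite.*

The proof is in Appendix A.

## 3 Elements of polymer expansions

**3.1. Polymers and activities.** A *$j$-polymer* is a non-empty union $X$ of squares $B(x,\ell_j)$. It need not be connected. We write $\#X$ for its number of components, connectivity being understood within layers, and put
$$\mathsf d_j(X)=\ell_j^{-1}\operatorname{diam}_\parallel X+\operatorname{diam}_\perp X .$$
If $X$ is connected, then
$$\operatorname{diam}X\le C\ell_j|X|_j,\qquad|X^{5\ell_{j+1}}|_{j+1}\le C(1+|X|_j/L).\tag{3.1}$$
Indeed, a maximal family of disjoint squares in $X$ has at most $|X|_j$ members. Walking around a spanning tree of their centers gives a path of length at most $C\ell_j|X|_j$ which passes within $3\ell_j$ of every point of $X$.

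A polymer meeting a set $U$ contains at least $\ell_j^2$ points of $U^{2\ell_j}$. So for $F\ge0$,
$$\sum_{X\cap U\ne\emptyset}F(X)\le|U^{2\ell_j}|_j\,\sup_x\sum_{X\ni x}F(X).\tag{3.2}$$

From now on $\theta$ may be complex, in the strip $|\operatorname{Im}\theta_x|<h:=\sqrt{\log L}$. An *activity on $X$* is a function $F(\Psi)$ which

- is holomorphic in $\theta$ in the strip,
- depends only on $(\theta_x\bmod\mathcal L,\eta_x,v_x)_{x\in X}$, and
- vanishes unless $B(y,\ell_j/2)\subset X$ for every vortex $y\in X$.

Its norm is
$$\|F\|_j=\sum_{w:X\to\mathcal L}W^{|w|_1}\sup_\Psi|F(\Psi)|\,e^{-\kappa Q_j(X,\eta_j)},$$
where the supremum is over $\Psi$ with $v=w$ on $X$ and $v=0$ on $X^{\ell_j/2}\setminus X$. The norm is submultiplicative for disjoint polymers. An activity on $\emptyset$ is a constant. For a family $K=(K(X))_X$ of activities, define
$$\Xi(K)=\sum_{\{X_i\}\text{ disjoint polymers}}1\Big\{v=0\text{ off }\bigcup_iX_i\Big\}\prod_iK(X_i).$$

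To insert observables, fix sites $x_1,x_2$ and commuting variables $t_1,t_2$ with $t_1^2=t_2^2=0$. We consider $K=\sum_{I\subset\{1,2\}}t^IK^I$ with $K^\emptyset$ translation invariant. Writing $x_I=\{x_i:i\in I\}$, set
$$\begin{aligned}\|K^\emptyset\|&=\sup_x\sum_{X\ni x}W^{\#X}e^{2|X|_j+\mathsf d_j(X)}\|K^\emptyset(X)\|_j,\\ \|K^I\|&=\sum_XW^{\#X}e^{2|X|_j+\mathsf d_j(X\cup x_I)}\|K^I(X)\|_j\qquad(I\ne\emptyset),\end{aligned}\tag{3.3}$$
and $\|K\|=\sum_I\|K^I\|$. The second sum includes $X=\emptyset$; these constants do not enter $\Xi(K)$. We write $\|\cdot\|^-$ for the weaker norm with $e^{|X|_j}$ in place of $e^{2|X|_j}$.

**3.2. Two resummations.** Write $X\sim X'$ if $X$ and $X'$ contain points of a common layer at distance at most $4\ell_{j+1}$. Suppose that to each $p$ in a finite set we attach a $j$-polymer $X_p$ and a weight $w_p\ge0$. Let $\mathsf t(p_0,\dots,p_k)$ be the number of spanning trees of the graph that $\sim$ induces on $\{0,\dots,k\}$.

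**Lemma 3.1.** *If $\varrho=\sup_x\sum_{p:X_p\ni x}w_pe^{|X_p|_j/4}\le1/C_L$, then*
$$\sum_{k\ge1}\frac1{k!}\sum_{p_1,\dots,p_k}\mathsf t(p_0,\dots,p_k)\,w_{p_1}\cdots w_{p_k}\le C_L\varrho\,e^{|X_{p_0}|_j/4}.$$

*Proof.* By (3.1) and (3.2), the weights $\tilde w=w/(C_L\varrho)\ge w$ satisfy
$$\sum_{p'\sim p}\tilde w_{p'}e^{|X_{p'}|_j/4}\le|X_p|_j/4.$$
Let $\Sigma_i(p)$ be the sum with weights $\tilde w$ over trees rooted at $p$ of depth at most $i$, including the trivial tree. Then $\Sigma_{i+1}(p)=\exp\sum_{p'\sim p}\tilde w_{p'}\Sigma_i(p')$, so $\Sigma_i(p)\le e^{|X_p|_j/4}$ by induction. Each term in the statement contains at least one weight, which gives the factor $C_L\varrho$. ∎

**Lemma 3.2** (Grouping). *Let $K^\sharp(X)$ be the sum of $\prod_iK(X_i)$ over $\sim$-connected families of disjoint polymers with union $X$. Then*
$$\Xi(K)=\sum_{\{X_i\}\text{ pairwise unrelated}}1\Big\{v=0\text{ off }\bigcup_iX_i\Big\}\prod_iK^\sharp(X_i).\tag{3.4}$$
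*If $\|K\|\le1/C_L$, then $\|K^\sharp-K\|^-\le C_L\|K\|^2$, the values at $\emptyset$ being ignored.*

*Proof.* For the identity, split each family into its $\sim$-connected components. For a connected family, $\#$, $|\cdot|_j$ and $\mathsf d_j+4L$ are subadditive, also when the sites $x_I$ are included. Apply Lemma 3.1 to the pairs $p=(X,I)$, with weights $e^{4L}$ times the summands of $\|K\|^-$. To bound the component $I=\emptyset$, root the tree at the polymer containing $x$. For the other components, root it at a factor carrying some $t_i$. ∎

The second resummation shrinks supports. A *piece* $p$ consists of a $j$-polymer $X_p$, a set $Y_p\subset X_p^{2\ell_{j+1}}$ which is empty or a $(j+1)$-polymer, and an activity $F_p$ on $Y_p$.

Let $\mathsf u(p_1,\dots,p_k)$ be the sum of $(-1)^{\text{edges}}$ over the connected spanning subgraphs of the graph induced by $\sim$. Penrose's inequality [21] states that $|\mathsf u|\le\mathsf t$. Define
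$$K'(Y)=\sum_{k\ge1}\frac1{k!}\sum_{\substack{p_1,\dots,p_k\\ Y_{p_i}\text{ disjoint},\ \bigcup_iY_{p_i}=Y}}\mathsf u(p_1,\dots,p_k)\prod_iF_{p_i}.\tag{3.5}$$
When these series are dominated as in Lemma 3.1,
$$\sum_{\{p_i\}\text{ pairwise unrelated}}1\Big\{v=0\text{ off }\bigcup_iY_{p_i}\Big\}\prod_iF_{p_i}=e^{K'(\emptyset)}\,\Xi(K').\tag{3.6}$$
To see this, sum over ordered tuples with the factor $1/k!$, and insert the redundant condition that the $Y_{p_i}$ are disjoint. Then expand $\prod_{i<i'}(1-1\{p_i\sim p_{i'}\})$ and decompose each graph into connected components. Components with empty $Y$ are unconstrained and exponentiate.

## 4 A renormalization step

We first describe the terms which do not contract. Let $u^\emptyset=(a,a',A)$, where $A(z)$ is a $2n\times2n$ matrix with $A(-z)=A(z)^T$. Define $V_j(u^\emptyset)$ by
$$\begin{aligned}&\ell_j^{-1}a\cdot\eta_x+a'\cdot\nabla\eta_x+\tfrac12\eta_x\cdot A(0)\eta_x&&\text{on }B(x,\ell_j),\\&\eta_x\cdot A(y_\perp-x_\perp)\eta_y&&\text{on }B(x,\ell_j)\cup B(y,\ell_j),\quad x_\parallel=y_\parallel,\ x\ne y.\end{aligned}$$
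For $i=1,2$, let $u^i=(\lambda_z)_z$. Define $V_j(u^i)$ to be $\ell_j\lambda_z\cdot\eta_y$ on $B(y,\ell_j)$, where $y=x_i+(0,z)$. Each of these polynomials is multiplied by the indicator that its polymer contains no vortex. Put $u^{12}=0$ and
$$|u^\emptyset|=|a|+|a'|+\sum_ze^{|z|}|A(z)|,\qquad|u^i|=\sum_ze^{|z|}|\lambda_z| .$$
By (2.7), $\|V_j(u)\|\le C_L|u|$. A *state* is a pair $\mathsf K=(u,R)$. It represents $K=V_j(u)+R$, and we set $\|\mathsf K^I\|=|u^I|+\|R^I\|$.

Finally, using (3.1), fix an integer $r\in[10\log L,C\log L]$ such that connected polymers with $|X|_j\le20\log L$ have diameter at most $r\ell_j$.

**Proposition 4.1** ($0\le j<J$). *On states with $\|\mathsf K^\emptyset\|\le4\varepsilon$ there is a map*
$$u'=\mathcal Au+\mathcal BR,\qquad R'=\mathcal CR+\mathcal N(\mathsf K)\tag{4.1}$$
*to states at scale $j+1$ such that, up to a non-zero factor independent of $t$,*
$$\int\Xi(K)\,d\nu_j=\exp\Big\{\sum_{I\ne\emptyset}t^IR'^I(\emptyset)\Big\}\int\Xi(K')\,d\nu_{j+1}.\tag{4.2}$$
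*The maps $\mathcal A,\mathcal B,\mathcal C$ are linear and act separately on each component $I$. One has $\mathcal A(a,a',A)=(La,a',A)$, $\mathcal Au^i=L^{-1}u^i$, $\|\mathcal B\|\le C_L$, and*
$$\|\mathcal C\|\le\begin{cases}\Upsilon L^{-1}&\text{for all }I,\\ \Upsilon L^{-2}&\text{if }|I|=1,\\ L^{-4}&\text{if }|I|=2\text{ and }|(x_1-x_2)_\parallel|>r\ell_j.\end{cases}\tag{4.3}$$
*Moreover $\mathcal N(0)=0$, and $\mathcal N$ commutes with rescaling of $t_1,t_2$. If two such states $\mathsf K,\bar{\mathsf K}$ have components of norm at most $M^{|I'|}$ for all $\emptyset\ne I'\subset I$, then*
$$\|\mathcal N^I(\mathsf K)-\mathcal N^I(\bar{\mathsf K})\|\le C_L\varepsilon\sum_{I'\subset I}(M/\varepsilon)^{|I\setminus I'|}\|\mathsf K^{I'}-\bar{\mathsf K}^{I'}\|.\tag{4.4}$$

In this section we abbreviate $\ell=\ell_j$, $\ell'=\ell_{j+1}$, $\Gamma=\Gamma_{j+1}$ and $\zeta=\zeta_{j+1}$.

**4.1. Cells.** Group the components of a polymer into $\sim$-connected classes, and call the union of a class a *cell*. A cell $X$ is *simple* if it is connected and $|X|_j\le20\log L$.

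A simple cell will be given a base point $x$ in its layer with $X\subset B(x,r\ell)$, and we put $Y=B(x,\ell')$. For other cells put $Y=X^{2\ell'}$. In both cases $Y$ is connected and contained in $X^{2\ell'}$. With $v_X=v1_X$, define
$$\mathsf TF(\Psi)=1\{v=0\text{ on }Y\setminus X\}\,e^{-\frac12(v_X,\Gamma v_X)}\,EF(\Psi+1_{X^{\ell'}}\zeta).$$
By the range of $\Gamma$, applying (2.4) to a term of (3.4) amounts to applying $\mathsf T$ in each cell.

All operators used below send a given vorticity $w$ in the cell to a single vorticity $w'$. Their *norm* is the factor by which they can increase the weighted supremum. The weight is $W^{|w|_1}e^{-\kappa Q_j(X,\eta_j)}$ before and $W^{|w'|_1}e^{-\kappa Q_{j+1}(Y,\eta_{j+1})}$ after, and the variables of the other cells are frozen.

These operators change the configuration only in $X^{\ell'}$, while the weights see it only in $X^{5\ell'/2}$. Distinct cells in one layer are more than $4\ell'$ apart. Hence *norms multiply over cells*. By (2.9), the norm of $\mathsf T$ is at most $e^{|X|_j/4}$.

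**Lemma 4.2.** *In a simple cell, without changing the $\nu_{j+1}$-integral, one may replace $\mathsf T$ by*
$$1\{v=0\text{ on }Y\}(\mathsf T^0+\mathsf T^1+\mathsf T^2)+\mathsf T^3,$$
*where $\mathsf T^i$ has norm at most $\Upsilon L^{-i}e^{|X|_j/4}$. As functions of the variables of the cell, $\mathsf T^0F$ is constant, $\mathsf T^1F$ is a linear form in $\ell'\eta_x$, and $\mathsf T^2F$ is a linear form in $\ell'^2\nabla\eta_x$ plus a quadratic form in $\ell'\eta_x$. Their coefficients obey the same bounds.*

*Proof.* Fix the vorticity $w$ and assume $|F|\le e^{\kappa Q_j(X,\eta_j)}$. Put
$$g=e^{|X|_j/4},\qquad\chi^2=Q_{j+1}(Y,\eta_{j+1}),\qquad\square=B(x,(r+1)\ell).$$
Using (2.7) for $|\alpha|\le2$ and the definition of $Q$ for $|\alpha|\geq3$, we have $Q_j(X,\eta_{j+1})\le\Upsilon L^{-2}\chi^2$. Since $\eta_j=\eta_{j+1}+\operatorname{curl}^*\Gamma v$, (2.8) gives
$$|\mathsf TF|\le g\,e^{-(w,\Gamma w)/4}\,e^{\kappa\chi^2/4}.\tag{4.5}$$
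All terms with $w\ne0$ are placed in $\mathsf T^3$.

*Case 1: $w\ne0$, and no coordinate of $w$ takes both signs.* Then $\bar w=\sum_yw_y\neq0$ and $\sum_y|w_y|\le C|\bar w|$. By (2.2) and (2.3),
$$(w,\Gamma w)\ge|\bar w|^2(\Gamma(0)-C\log\log L)\ge12\log L.$$
So (4.5) gains the factor $L^{-3}$.

*Case 2: the coordinate of a basis vector $e$ is positive at some $y_+$ and negative at some $y_-$.* Choose $e,y_\pm$ and a dual path of length at most $Cr\ell$ joining them, by a translation-covariant rule. Let $m'$ equal $\pm e$ on the edges crossed by the path, so that $\operatorname{curl}m'=e(1_{y_+}-1_{y_-})$.

Apply (2.5) at scale $j+1$ to this term. The shift is supported in $B(x,\ell'/2)$, and the new vorticity $w'=w-\operatorname{curl}m'$ has $|w'|_1=|w|_1-2$. By (2.7) and (2.1),
$$|(m',\eta_{j+1})|\le C\chi,\qquad Q_{j+1}(\Lambda,S_{j+1}m')\le C,\qquad(m',S_{j+1}m')\ge0 .$$
By (4.5), the new term is at most $Cg\,e^{\kappa\chi^2/2+C\chi}\le Cg\,e^{\kappa\chi^2}$. The resulting operator has norm at most $CgW^{-2}\le gL^{-3}$.

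*Case 3: $w=0$.* Choose a representative with $m=0$ near $Y$, and write $\theta_y=\phi_y+\omega\cdot(y-x)$. There $\eta=\eta_j=\eta_{j+1}=\nabla\phi$. As $F$ and its weight see only $X^{\ell/2}$ within this cell, we may prescribe $\phi$ freely on $\square$. Put $G(\phi)=EF(\phi+\zeta)$, so that
$$|G(\phi)|\le g\,e^{2\kappa Q_j(X,\nabla\phi)}.\tag{4.6}$$

Let $\|\xi\|=\max\{Q_j(X,\nabla\xi)^{1/2},\max_\square|\xi|\}$, and let $\phi^{(i)}(y)=\sum_{|\alpha|\le i}\binom{y-x}{\alpha}\nabla^\alpha\phi_x$. The differences of $\phi-\phi^{(i)}$ of order at most $i$ vanish at $x$. Summing along paths and using (2.7), its differences of order $o\le3$ are at most $\Upsilon\ell^{-o}L^{-i-1}\chi$ on $\square$, for $i\le2$. Those of order four and five contribute at most $CL^{-6}\chi^2$ to $Q_j$. Hence
$$\|\phi-\phi^{(i)}\|\le\Upsilon L^{-i-1}\chi,\qquad i=0,1,2.\tag{4.7}$$

Both $F$ and $G$ are $\mathcal L$-periodic in the constant mode of $\phi$. Let $F_k,G_k$, $k\in\mathcal L$, be their Fourier components, so that $F_k(\phi+y)=e^{ik\cdot y}F_k(\phi)$ for constant $y$. They obey the same bounds as $F$ and $G$.

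Put $\xi=\phi-\phi_x$ and suppose first that $\|\xi\|\le\frac12$. Since the strip is convex, $G_k(\phi)=e^{ik\cdot\phi_x}G_k(\xi)$. We bound the terms $k\ne0$ by a complex shift, as in [6]. For $s\in\mathbb R^n$, the Cameron–Martin formula gives
$$G_k(\xi)=e^{(ik\cdot s-\frac12s\cdot s)\Gamma(0)}\,E\big[e^{-s\cdot\zeta_x}F_k\big(\xi+\zeta+s(\Gamma(\cdot-x)-\Gamma(0))\big)\big].$$
By (2.2), the argument of $F_k$ stays in the strip on $\square$ for complex $|s|\le2b$, so the identity extends to these $s$. Take $s=ibk/|k|$. The prefactor is then at most $e^{-b|k|\Gamma(0)/2}$.

By (2.8), the shift costs at most $e^{C\kappa b^2\Gamma(0)}$ in the bound on $F_k$. Also $|e^{ik\cdot\phi_x}|\le e^{h|k|}$. Each of these two factors is at most $e^{b|k|\Gamma(0)/8}$. Therefore, by (2.3),
$$\sum_{k\ne0}|G_k(\phi)|\le Cg\sum_{k\neq0}e^{-b|k|\Gamma(0)/4}\le CgL^{-3}.$$

The function $G_0$ is holomorphic and bounded by $Cg$ on the unit ball of $\|\cdot\|$. Cauchy's estimates bound its first two derivatives at $0$ by $Cg$, and give
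$$\big|G(\phi)-G_0(0)-DG_0(0)\xi-\tfrac12D^2G_0(0)[\xi,\xi]\big|\le Cg\,(L^{-3}+\|\xi\|^3)\,e^{2\kappa\|\xi\|^2}.\tag{4.8}$$
For $\|\xi\|>\frac12$, (4.8) follows directly from (4.6).

With $\xi_i=\phi^{(i)}-\phi^{(i-1)}$, define
$$\mathsf T^0F=G_0(0),\qquad\mathsf T^1F=DG_0(0)\xi_1,\qquad\mathsf T^2F=DG_0(0)\xi_2+\tfrac12D^2G_0(0)[\xi_1,\xi_1].$$
These have the stated form. The bounds follow from $\|\binom{\cdot-x}{\alpha}\|\le\Upsilon\ell^{|\alpha|}$ and (2.7). By (4.7) and (4.8), the remainder $\mathsf T^3F$ is at most
$$\Upsilon gL^{-3}(1+\chi)^3e^{\kappa\chi^2/2}\le\Upsilon gL^{-3}e^{\kappa\chi^2}.\qquad∎$$

**4.2. Proof of Proposition 4.1.** Write $K^\sharp=V_j(u)+R+(K^\sharp-K)$ in (3.4) and apply (2.4). We split the resulting terms into pieces.

The expectation of a polynomial in $V_j(u)$ is the same polynomial plus a constant. Assign the polynomial to the concentric squares of radius $\ell'$, and the constant to $Y_p=\emptyset$. This produces $V_{j+1}(\mathcal Au)$. The constants vanish unless $I=\emptyset$.

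Now take a term of $R$ or $K^\sharp-K$, with index $I$ and polymer $X$. Call it *narrow* if $\operatorname{diam}_\parallel(X\cup x_I)\le r\ell$. Base points of simple cells are chosen as follows.

- If the term is narrow, all base points have the same parallel coordinate. This is that of the first site of $x_I$ if $I\ne\emptyset$. If $I=\emptyset$, it is that of a point $x\in X$, and we average over $x$.
- Otherwise, use the lexicographically first point of each simple cell.

Apply Lemma 4.2. A piece is obtained by choosing a label $0,1,2$ or $3$ in each simple cell. Its set $Y_p$ is the union of the sets $Y$ of all cells *except those labelled $0$*. The indicators attached to the omitted cells are supplied by the global indicator in (3.6). Applying (3.6) defines $K'$ and proves (4.2).

Give a piece the weight
$$w_p=W^{\#Y_p}\,e^{2|Y_p|_{j+1}+\mathsf d_{j+1}(X\cup x_I)+4}\,\|F_p\|_{j+1}.$$
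Compare $w_pe^{|X|_j/4}$ with the contribution of the original term to $\|\cdot\|^-$. Apart from the averaging weight, the ratio is at most $\exp\{4-\operatorname{diam}_\parallel(X\cup x_I)/(2\ell)\}$ times one factor for each cell $X_c$. By (3.1), (2.9) and Lemma 4.2, these factors are as follows.

| Cell | Factor |
|---|---|
| simple, label $i=1,2,3$ | $\Upsilon L^{-i}$ |
| simple, label $0$ | $\Upsilon W^{-1}\le L^{-4}$ |
| not simple | $C^{\#X_c}W^{1-\#X_c}e^{-\lvert X_c\rvert_j/4}\le L^{-4}$ |

In particular, the factors of any one cell sum to at most $\Upsilon/L<1$.

Call a piece of $R^I$ *principal* if it is narrow, all its cells are simple, and its labels are non-zero with sum at most $2-|I|$. Distinct cells of a narrow polymer lie in distinct layers. By Lemma 4.2 and translation invariance, the principal pieces therefore add up to $V_{j+1}(\mathcal BR)$, with $\|\mathcal B\|\le C_L$.

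Let $\mathcal CR$ be the sum of the other pieces of $R$, discarding the constants with $I=\emptyset$. By the table, their total ratio is at most $\Upsilon L^{|I|-3}$ for narrow terms, and at most $e^{4-r/2}\le L^{-4}$ for the others. When $I=\emptyset$ there is an additional factor $CL^2$ from (3.2), since $x\in Y_p$ only forces $X$ to meet $B(x,2\ell')$. This proves (4.3).

All remaining terms form $\mathcal N(\mathsf K)$. They are the pieces of $K^\sharp-K$ and the terms with $k\ge2$ in (3.5). For a connected family of pieces, $\prod_iw_{p_i}$ dominates the weighted norm of their product in (3.3). Lemmas 3.1 and 3.2, with the trees rooted as before, give
$$\|\mathcal N(\mathsf K)\|\le C_L\|\mathsf K\|^2\qquad\text{for }\|\mathsf K\|\le1/C_L.$$
The map $\mathcal N$ is a uniformly convergent sum of bounded polynomial maps on a complex Banach space. By Cauchy's estimate, it is $C_L\varepsilon$-Lipschitz on the ball of radius $7\varepsilon$.

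Every step commutes with $t_i\mapsto s_it_i$. This extends the map to arbitrary components with $I\neq\emptyset$. Taking $s_i=\varepsilon/M$ for $i\in I$, and $s_i=0$ otherwise, gives (4.4). ∎

The construction preserves reality on real configurations, so the coefficients $u$ below are real.

## 5 Comparison with a Gaussian stack

**5.1. The first step.** On $\Lambda$, use (1.1) with the sets $U$ of diameter less than $N/2$. Fix $|(a,a',A)|\le\varepsilon$ and set $\omega=-a/\ell_0$. Let $f_i$, $i=1,2$, be an observable of one of two types:

- $f_i=\ell_0\,\mathsf e\cdot\eta_{x_i,1}$, which is $\ell_0\tau_{x_i}\mathsf j$ plus a constant. We let $\lambda^i$ be the corresponding coefficient in $V_0$, of norm one.
- $f_i$ is the translate to $x_i$ of a real local function, multiplied by a sufficiently small constant depending on that function, $L$, $W$ and $\varepsilon$. We put $\lambda^i=0$.

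For $|\bar\lambda^i|\le2$, let $\bar f_i=\ell_0\sum_z\bar\lambda^i_z\cdot\eta_{x_i+(0,z)}$. We compare
$$\mathcal Z=\sum_{\text{spins}}e^{-H}\prod_{i=1,2}(1+t_if_i),\qquad\bar{\mathcal Z}=\int1\{v=0\}\,e^{\frac12(\eta,A\eta)}\prod_{i=1,2}(1+t_i\bar f_i)\,d\nu_{-1},\tag{5.1}$$
where $(A\eta)_x=\sum_zA(z)\eta_{x+(0,z)}$. The coefficients of $t_1t_2$ in their logarithms are the covariances in the two models.

**Lemma 5.1.** *If $\|\Phi\|_\beta<\varepsilon^2$, then up to factors independent of $t$, $\mathcal Z=\int\Xi(K_0)\,d\nu_0$ and $\bar{\mathcal Z}=\int\Xi(\bar K_0)\,d\nu_0$, where*
$$u_0=((a,a',0),\lambda^1,\lambda^2),\qquad\bar u_0=((0,0,A),\bar\lambda^1,\bar\lambda^2),\qquad\|R_0^I\|,\|\bar R_0^I\|\le C_L\varepsilon^{2-|I|}.$$

*Proof.* Identify spin configurations with those $\Psi$ for which $\theta\in q^{-1}\mathcal L$ and the cutoff on $m$ holds. Extend $\Phi_U$, and observables of the second type, by zero where the cutoff fails on their support. Up to a constant,
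$$-\tfrac12\sum_x|(\nabla\theta+m)_x|^2=-\tfrac12(\eta,\eta)+\sum_x(\ell_0^{-1}a\cdot\eta_x+a'\cdot\nabla\eta_x).$$

Apply (2.4) with $j=-1$. As in [2], we smooth the discrete spins by splitting $\zeta_0$ into white noise of variance $\gamma$ and an independent field $\zeta'$. Let $p_\gamma$ be the Gaussian density on $\mathbb R^n$ with covariance $\gamma\,\mathrm{Id}$. The original spin $\theta'_x$ is then integrated against $\pi_{\theta_x+\zeta'_x}$, where
$$\pi_\theta=q^{-n}\operatorname{vol}(\mathbb R^n/\mathcal L)\sum_{\theta'\in q^{-1}\mathcal L}p_\gamma(\theta'-\theta)\,\delta_{\theta'}.$$
For $\bar{\mathcal Z}$, take $\pi_\theta=p_\gamma(\theta'-\theta)d\theta'$. These measures are holomorphic in $\theta$, and in the strip
$$\int e^{|\theta'-\theta|^2/(4\gamma)}\,d|\pi_\theta|\le C_L.$$
By Poisson summation, $\int d\pi_\theta\to1$ and $\int(\theta'-\theta)\,d\pi_\theta\to0$ uniformly in the strip as $q\to\infty$.

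Expand the integrand into products of the following factors. Each has a set of base points and a size.

| Factor | Base points | Size |
|---|---|---|
| $e^{-\Phi_U}-1$ | $U$ | $2\lVert\Phi_U\rVert_\infty$ |
| $e^{P-EP(\nabla\zeta_0)}-1$, for $P$ a polynomial in $V_0(u_0^\emptyset)$, resp. $V_0(\bar u_0^\emptyset)$ | its one or two centers | its coefficients |
| $-1\{\text{the cutoff fails at }x\}$ | $x$ | $o_q(1)$ |
| $e^{-q\lvert v_y\rvert_1}$, present for every vortex $y$ | $y$ | $\sum_{w\neq0}(We^{-q})^{\lvert w\rvert_1}=o_q(1)$ |
| $t_if_i$, or a summand of $t_i\bar f_i$ | its center, or its support for the second type | its coefficient, or its sup norm |

At each site farther than $2$ within its layer from all base points, also write $\int d\pi=1+(\int d\pi-1)$. This gives further one-site factors of size $o_q(1)$. In $\bar{\mathcal Z}$ there are no $\Phi$ or cutoff factors, and the vortex factor is zero.

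Attach to each factor the $\ell_0$-neighborhood of its base points, and group factors whose neighborhoods overlap. The integrations and $e^{-\frac12(v,\Gamma_0v)}$ factorize over groups. Summing over groups with union $X$ defines $K_0(X)$ and $\bar K_0(X)$.

To bound a group, let $\eta'$ be the field of $(\theta',m)$ and let $\kappa'>0$ be a small constant. Each factor is at most $C$ times its size times $\exp\{\kappa'\sum|\eta'_y|^2\}$, summed over sites within distance one of its base points in their layers. For the cutoff, this holds because failure forces $|\eta'_x|\ge q-C$.

A site can belong to many two-layer factors, so we refine this bound. The transverse diameter of the group, including the sites $x_I$, is controlled along a shortest chain of overlapping factors. Each site occurs in at most two factors of such a chain. For a two-layer factor of separation $z$ outside the chain, use $\kappa'e^{-|z|}$ in place of $\kappa'$. This is possible since $|A(z)|\le\varepsilon e^{-|z|}$. It multiplies the size by $e^{|z|}$, which is the weight in (3.3) that this factor is not needed to supply. The exponents now add up to at most $C\kappa'$ at each site.

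Write
$$\eta'=\eta_0+\operatorname{curl}^*\Gamma_0v+\nabla\zeta'+\nabla(\theta'-\theta-\zeta'),$$
where $\eta_0$ is the field $\eta_j$ at scale $j=0$. For small $\kappa'$, the first term is absorbed by $e^{\kappa Q_0(X,\eta_0)}$. The second is absorbed by $e^{-\frac12(v,\Gamma_0v)}$, since $-\Delta\Gamma_0\le1$. The last two integrate to at most $C_L$ per base point.

Now rescale $t_i$ by $\varepsilon$. For large $\beta$ and $q$, Lemma 3.1 applies with $\varrho\le C_L\varepsilon$, so groups of at least two factors have total norm at most $C_L\varepsilon^2$. A single polynomial factor or linear observable gives the corresponding term of $V_0$, up to errors of total norm $C_L\varepsilon^2+o_q(1)$. All other single factors have total norm at most $C_L\varepsilon^2$. ∎

**5.2. The Gaussian flow.** The estimates of Proposition 4.1 would allow the marginal coefficients to drift by $C_L\varepsilon^2$ at every step. For the Gaussian stack, an exact identity rules this out.

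**Lemma 5.2.** *The iterates of $\bar{\mathsf K}_0$ exist for all $j\le J$, and*
$$|\bar u_j^\emptyset|\le2\varepsilon,\qquad\|\bar R_j^\emptyset\|\le C_L\varepsilon^2,\qquad\|\bar{\mathsf K}_j^i\|\le C_LL^{-7j/8}\quad(i=1,2).\tag{5.2}$$

*Proof.* First take $t=0$. The initial activities vanish in the presence of vortices. Otherwise they are even functions of the curl-free field $\eta$, given by formulas not involving $\omega$. Products, Gaussian averages and the Taylor projections of Lemma 4.2 preserve these properties. Hence $\bar u_j^\emptyset=(0,0,A_j)$.

No vortex pair is ever removed in this flow, so the steps leading to (4.2) are pointwise identities:
$$\Xi(\bar K_j)(\eta)=\mathrm{const}\cdot E\exp\tfrac12\big(\eta+\nabla\zeta_{\le j},A(\eta+\nabla\zeta_{\le j})\big),\qquad\zeta_{\le j}=\zeta_0+\dots+\zeta_j.$$
Take $\eta$ equal to a constant $p_z\in N^{-1}\mathcal L^2-\omega$ in layer $z$. The cross terms sum to zero, so
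$$\log\Xi(\bar K_j)(p)=\mathrm{const}+\tfrac12N^2(p,Ap).\tag{5.3}$$

Suppose that $\|\bar{\mathsf K}_j^\emptyset\|\le4\varepsilon$ and $|p_z|\le C/\ell_j$, with $C$ depending only on $\mathcal L$. Then $\kappa Q_j(X,p)\le|X|_j/4$. Expand the same logarithm by (3.4)–(3.6), with constant pieces $\bar K_j^\sharp(X)(p)$. This gives $\frac12N^2(p,A_jp)$, plus the terms of $\bar R_j$, plus terms with at least two activities.

Take a second difference around a point with $|p_z|\le C/N$, with increments $e/\ell_j$ in layer $0$ and $e'/\ell_j$ in layer $z$. Here $e,e'$ range over the basis of $\mathcal L^2$. Only terms meeting both layers contribute.

Multiply by $e^{|z|}$ and sum over $z$. The number of layers met by a term is absorbed by the factors $W^{\#X}$, and $e^{|z|}$ by the factors $e^{\mathsf d_j(X)}$. Dividing by $(N/\ell_j)^2$, and using (3.2) and Lemmas 3.1 and 3.2, we obtain from (5.3)
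$$\sum_ze^{|z|}|A_j(z)-A(z)|\le C_L(\|\bar R_j^\emptyset\|+\varepsilon^2).\tag{5.4}$$

Now assume the first two bounds of (5.2) at scale $j$. Proposition 4.1 gives $\|\bar R_{j+1}^\emptyset\|\le\frac12\|\bar R_j^\emptyset\|+C_L\varepsilon^2$ and $|\bar u_{j+1}^\emptyset|\le3\varepsilon$. Then (5.4) improves the latter to $2\varepsilon$, which closes the induction.

On the component $i$, the linear part of (4.1) is triangular, with diagonal blocks of norm at most $L^{-1}$. By (4.4), $\|\mathcal N^i\|\le C_L\varepsilon\|\bar{\mathsf K}_j^i\|$. Choose $\vartheta>0$ with $\vartheta\|\mathcal B\|\le L^{-2}$ at all scales. In the equivalent norm $\vartheta|u|+\|R\|$, each step contracts by $2/L\le L^{-7/8}$. ∎

**5.3. Tuning.** The parameters $(a,a')$ only change the representation of $\mathcal Z$, while $A$ and $\bar\lambda^i$ specify the Gaussian model. We choose them so that the two flows merge.

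**Proposition 5.3.** *There is a choice of $(a,a',A)$, and of $\bar\lambda^i$ with $|\bar\lambda^i-\lambda^i|\le\varepsilon^{1/2}$, such that the iterates of $\mathsf K_0$ exist for $j\le J$ and*
$$\|\mathsf K_j^\emptyset-\bar{\mathsf K}_j^\emptyset\|\le2\varepsilon L^{-j/2},\qquad\|\mathsf K_j^i-\bar{\mathsf K}_j^i\|\le L^{-5j/4}\quad(i=1,2).\tag{5.5}$$

*Proof.* Consider first the component $\emptyset$, and drop the superscript. Let $\mathcal D$ be the compact convex set of real sequences $(\delta_j)_{j\le J}$ with $|\delta_j|\le\varepsilon L^{-j/2}$.

Given $\delta\in\mathcal D$, write $\delta_0=(a,a',-A)$. This determines $\omega$, $R_0$ and the Gaussian flow. Define
$$u_j=\bar u_j+\delta_j,\qquad R_{j+1}=\mathcal CR_j+\mathcal N(u_j,R_j).$$
We claim that $\|R_j-\bar R_j\|\le\varepsilon^{3/2}L^{-j/2}$. This holds for $j=0$ by Lemma 5.1. If it holds at scale $j$, then $\|\mathsf K_j\|\le4\varepsilon$, and (4.3) and (4.4) give
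$$\|R_{j+1}-\bar R_{j+1}\|\le(\Upsilon L^{-1}\varepsilon^{3/2}+C_L\varepsilon^2)L^{-j/2}\le\varepsilon^{3/2}L^{-(j+1)/2}.$$

Since $\|\mathcal A^{-1}\|\le1$, the formula
$$\tilde\delta_j=-\sum_{k=j}^{J-1}\mathcal A^{-(k-j+1)}\mathcal B(R_k-\bar R_k)\tag{5.6}$$
gives $|\tilde\delta_j|\le C_L\varepsilon^{3/2}L^{-j/2}$. Here $\mathcal B$ is taken at scale $k$. Thus $\delta\mapsto\tilde\delta$ maps $\mathcal D$ into itself.

This map is continuous. Indeed, for fixed $m$, every activity is jointly continuous in $(\delta,\theta)$. It is obtained from the initial data by finitely many sums, series, Gaussian averages, and Fourier and Cauchy integrals, all of which converge locally uniformly by the estimates above.

Brouwer's theorem gives a fixed point. There $\delta_{j+1}=\mathcal A\delta_j+\mathcal B(R_j-\bar R_j)$, so $(u_j,R_j)$ is a trajectory of (4.1).

Keep this choice and repeat the argument on the component $i$, with $\delta_0=\lambda^i-\bar\lambda^i$ and $|\delta_j|\le\varepsilon^{1/2}L^{-5j/4}$. The claim is now $\|R_j^i-\bar R_j^i\|\le\varepsilon^{3/4}L^{-5j/4}$. It holds initially by Lemma 5.1. It propagates because (4.3), (4.4) and (5.2) bound the next difference by
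$$(\Upsilon L^{-2}\varepsilon^{3/4}+C_L\varepsilon^{3/2})L^{-5j/4}+C_L\varepsilon L^{-7j/8-j/2}.$$
Now $\mathcal A^{-1}=L$, and (5.6) gives $|\tilde\delta_j|\le C_L\varepsilon^{3/4}L^{-5j/4}$. A fixed point exists as before. ∎

## 6 Conclusion

**6.1. Covariances on the torus.** Let $\operatorname{cov}_N$ and $\overline{\operatorname{cov}}_N$ be the covariances of $f_1,f_2$ and of $\bar f_1,\bar f_2$ in the two models of (5.1), tuned by Proposition 5.3. Put $x=x_2-x_1$. Constants $C_*$ may depend on all the fixed parameters, but not on $x$, $N$ or $\Phi$.

**Proposition 6.1.**
$$\limsup_{J\to\infty}|\operatorname{cov}_N-\overline{\operatorname{cov}}_N|\le C_*(1+|x_\parallel|)^{-17/8}e^{-|x_\perp|}.$$

*Proof.* By (4.2),
$$\operatorname{cov}_N=\sum_{j=1}^JR_j^{12}(\emptyset)+[t_1t_2]\log\int\Xi(K_J)\,d\nu_J,\tag{6.1}$$
and likewise for the Gaussian model. Let $j_*$ be the first scale with $r\ell_{j_*}\ge|x_\parallel|$. Put $\vartheta_j=L^{-3}$ for $j<j_*$, and $\vartheta_j=\frac12$ otherwise.

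By (5.2) and (5.5), the components $1$ and $2$ of both flows are at most $C_*L^{-7j/8}$. Apply (4.4) to $\mathsf K_j$ and its part with $t=0$, taking
$$M=\max\{\|\mathsf K_j^1\|,\|\mathsf K_j^2\|,\|R_j^{12}\|^{1/2}\}.$$
With Young's inequality and (4.3), this gives
$$\|R_{j+1}^{12}\|\le\vartheta_j\|R_j^{12}\|+C_*L^{-7j/4},$$
and the same for $\bar R^{12}$. Hence both components are at most $M_j^2$, where $M_j=C_*L^{-7\min(j,j_*)/8}$. They also tend to zero as $j\to\infty$, uniformly in $J$.

Next apply (4.4) to the two flows with $M=M_j$. By (5.5), $D_j=\|R_j^{12}-\bar R_j^{12}\|$ satisfies
$$D_{j+1}\le\vartheta_jD_j+C_*(M_jL^{-5j/4}+M_j^2L^{-j/2}).$$
Thus $D_j\le C_*L^{-17j/8}$ for $j\le j_*$, and $\sum_{j\ge j_*}D_j\le C_*L^{-17j_*/8}$. By (3.3), for large $N$,
$$|R_j^{12}(\emptyset)-\bar R_j^{12}(\emptyset)|\le D_j\,e^{-|x_\parallel|/\ell_j-|x_\perp|}.$$
Summing over $j$ gives the stated bound.

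It remains to show that the last term of (6.1) tends to zero. At scale $J$, the relation $X\sim X'$ means that $X$ and $X'$ share a layer. The integral of (3.4) therefore factorizes. By (2.10), integration over the layers met by $X$ costs at most $C^{\#X}\le W^{\#X}$.

The logarithm is then given by (3.5) with constant pieces. If $s^{|I|}\|\mathsf K_J^I\|\le\varepsilon$ for all $I\ne\emptyset$, Lemma 3.1 bounds its coefficient of $t_1t_2$ by $C_L\varepsilon/s^2$. We may let $s\to\infty$ with $J$. The Gaussian model is treated identically. ∎

**6.2. Proof of Theorem 1.1.** We first compute $\overline{\operatorname{cov}}_N$. In the Gaussian model, $\eta=\nabla\phi+p$ with $\phi$ and $p$ independent.

The weight of $p$ is $\exp\{-\frac12N^2(p,(1-A)p)\}$, and each $p_z$ ranges over a translate of $N^{-1}\mathcal L^2$. So the expectation of $\exp\{\frac14N^2\sum_z|p_z|^2\}$ is at most $C^{N^{d-2}}$. Jensen's inequality and translation invariance give $E|p_z|^2\le CN^{-2}$. Hence $p$ does not contribute in the limit.

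Let $\Pi=\nabla(-\Delta)^{-1}\nabla^*$. The covariance of $\nabla\phi$ is
$$\Pi_A=\sum_{i\ge0}\Pi(A\Pi)^i.$$
Take the Fourier transform in $x_\parallel$ only. We regard the symbol as taking values in the Banach algebra of matrix sequences with norm $\sum_ze^{|z|}|\cdot|$. For $|\alpha|\le3$ we have $|\partial^\alpha\hat\Pi(k)|\le C|k|^{-|\alpha|}$, and differentiating the series gives
$$\|\partial^\alpha(\hat\Pi_A-\hat\Pi)(k)\|\le C\varepsilon|k|^{-|\alpha|}.$$
For fixed $x_\parallel$, the Fourier sums on the torus therefore differ from the corresponding integrals by $o(1)$, uniformly in $A$. Decompose these integrals dyadically in $|k|$, and integrate by parts three times where $|k|>1/|x_\parallel|$. Up to $o(1)$, this gives
$$|\Pi(x_\parallel)|\le\frac{C}{(1+|x_\parallel|)^2},\qquad\sum_ze^{|z|}|(\Pi_A-\Pi)(x_\parallel,z)|\le\frac{C\varepsilon}{(1+|x_\parallel|)^2}.\tag{6.2}$$
Since $|\bar\lambda^i|\le2$, (6.2) and Proposition 6.1 prove (1.2) for every weak limit point of the torus measures.

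The entry $\Pi_{11}(ke_1)$ is the second difference along $e_1$ of the potential kernel of $-\Delta$. By the standard asymptotics of that kernel and its differences [16, §4.4], it equals $-(1+o(1))/(2\pi k^2)$.

Take both observables of the first type, and $x=ke_1$. Since $|\bar\lambda^i-\lambda^i|\le\varepsilon^{1/2}$, every torus limit satisfies
$$\Big|k^2\operatorname{cov}(\mathsf j,\tau_{ke_1}\mathsf j)+\frac1{2\pi}\Big|\le C\varepsilon^{1/2}+o(1)+C_*k^{-1/8}\qquad(k\to\infty),$$
uniformly in $\Phi$. This gives (1.3) for torus limits.

Finally, we pass to all ergodic Gibbs measures by a convexity argument in the spirit of [15]. Let $\mathcal G(\Phi)$ be the compact convex set of translation-invariant Gibbs measures of (1.1). We use the following standard facts [12, Chs. 4, 14, 15]:

- Torus limits belong to $\mathcal G(\Phi)$, as do limits of elements of $\mathcal G(\Phi')$ as $\Phi'\to\Phi$.
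- The elements of $\mathcal G(\Phi)$ maximize entropy density minus energy density among translation-invariant measures.
- The extreme points of $\mathcal G(\Phi)$ are exactly its ergodic elements.

Let $\mathcal M\subset\mathcal G(\Phi)$ be the closed subset on which (1.2) and (1.3) hold with the constants just obtained. Fix $\mu\in\mathcal G(\Phi)$ and a real local function $f$. For small $s>0$, adding $-s\sum_x\tau_xf$ to the Hamiltonian keeps the perturbation in the open ball of radius $\varepsilon^2$. Let $\mu_s$ be a torus limit for this interaction.

Adding the variational inequalities for $\mu$ and $\mu_s$ gives $\mu(f)\le\mu_s(f)$. Every limit point of $\mu_s$ as $s\downarrow0$ lies in $\mathcal M$. Hence $\mu(f)\le\max_{\mu'\in\mathcal M}\mu'(f)$ for all local $f$.

By the Hahn–Banach theorem, $\mathcal G(\Phi)$ is the closed convex hull of $\mathcal M$. By Milman's converse to the Krein–Milman theorem, all its extreme points lie in $\mathcal M$. ∎

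## A Gaussian estimates

*Proof of Lemma 2.1.* Choose an even Schwartz function $\psi\ge0$ whose Fourier transform is supported in $[-1,1]$, with $\int_0^\infty s\psi(s)\,ds=1$. Write the symbol of $-\Delta$ as $16\sin^2(y/2)$ with $y\in[0,\pi]$, so that $y\asymp|k|$. Put
$$\psi_s=\sum_{i\in\mathbb Z}\psi(s(y-2\pi i)).$$
By Poisson summation, $\psi_s$ is a polynomial of degree at most $s$ in that symbol. It equals a positive constant divided by $s$ when $s\le1$. For $s\ge1$, it is at most $C(1+s|k|)^{-22}$. Moreover,
$$\frac14\int_0^\infty s\psi_s\,ds=\frac14\sum_i(y-2\pi i)^{-2}=\frac1{16\sin^2(y/2)}.$$

Define $\hat\Gamma_j=\frac14\int_{\ell_{j-1}/8}^{\ell_j/8}s\psi_s\,ds$, with $\ell_{-1}=0$. The range property and (2.1) follow. Strict positivity of $\hat S_j$ holds because $\psi$ is real analytic and $\hat S_j(0)=1$.

By (2.1), the symbol of $-\Delta\Gamma_{j+1}=1+\Delta\Gamma_{\le j}-S_{j+1}$ is at least $\frac12$ for $C/\ell_{j+1}\le|k|\le c/\ell_j$. This gives the first bound in (2.2). For the second, integrate $1-\cos(k\cdot y)$ against $\hat\Gamma_{j+1}\le C|k|^{-2}(1+\ell_j|k|)^{-20}$. ∎

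*Proof of Lemma 2.3.* The quadratic form $f\mapsto Q_j(\Lambda,Df)$ has symbol at most $C|k|^2(1+\ell_j|k|)^8$. By (2.1),
$$Q_j(\Lambda,D\Gamma^{1/2}\xi)\le C\|\xi\|_2^2,\qquad EQ_j(X,\nabla\zeta)\le C|X|_j.\tag{A.1}$$
Together with $\det(1-B)^{-1/2}\le e^{\operatorname{tr}B}$ for $0\le B\le\frac12$, this proves (2.8). The same bounds hold with $G_j$ in place of $\Gamma$.

To obtain (2.10), use (2.6) and bound $Q_J(P,\eta_J)$ by three times the sum of its values on the three summands. The term in $\phi$ has bounded expectation, and the term in $v$ is absorbed by $e^{-\frac12(v,G_Jv)}$. The sum over $p$ is bounded above, and the normalizing sum is bounded below, uniformly over translates of $N^{-1}\mathcal L^2$. The same argument gives finiteness at every scale.

For (2.9) we may take $\eta$ real, since the imaginary part is not shifted and $Q_j\le Q_{j+1}$. Write $\ell'=\ell_{j+1}$ and $Y=X^{\ell'}$, and put
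$$\varrho=\nabla\Gamma^{1/2}\xi+\operatorname{curl}^*\Gamma^{1/2}\xi',\qquad s^2=\|\xi\|_2^2+\|\xi'\|_2^2 .$$
We claim that
$$\kappa Q_j(X,\eta+\varrho)\le\kappa Q_{j+1}(Y,\eta)+\tfrac12s^2.\tag{A.2}$$

Let $y=\min\{1,4\operatorname{dist}(\cdot,X)/\ell'\}$, with distance measured within layers, and let $g=1-y^2\ge1_X$. Then
$$\sum_X|\eta+\varrho|^2\le\sum_Yg|\eta|^2+2(g\eta,\varrho)+\|\varrho\|_2^2 .$$
Summation by parts and $\hat\Gamma\le C\ell'^2$ give $|(g\eta,\varrho)|\le C\ell's\|\nabla(g\eta)\|_2$. In the discrete product rule, evaluate $\eta$ at the endpoint where $y$ is larger. There $|\nabla_ig|\le8y/\ell'$, so
$$\ell'^2\|\nabla(g\eta)\|_2^2\le C\sum_Y(y^2|\eta|^2+\ell'^2|\nabla\eta|^2).$$
Consequently,
$$\kappa\sum_X|\eta+\varrho|^2\le\kappa\sum_Y(1-y^2+C\kappa y^2)|\eta|^2+C\kappa^2\ell'^2\sum_Y|\nabla\eta|^2+\tfrac14s^2+\kappa\|\varrho\|_2^2 .$$
For $|\alpha|\ge1$, use
$$\ell_j^{2|\alpha|}|\nabla^\alpha(\eta+\varrho)|^2\le2L^{-2}\ell'^{2|\alpha|}|\nabla^\alpha\eta|^2+2\ell_j^{2|\alpha|}|\nabla^\alpha\varrho|^2.$$
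By (A.1), $2\kappa Q_j(\Lambda,\varrho)\le\frac14s^2$. This proves (A.2) for small $\kappa$.

Finally, take $\xi'=\Gamma^{1/2}f$ and $\zeta=\Gamma^{1/2}\xi$, with $\xi$ standard Gaussian. The left side of (2.9) is the integral of the exponential of a concave quadratic function of $\xi$. Completing the square, it equals $Ee^{\kappa Q_j(X,\nabla\zeta)}$ times the exponential of the maximum of that function. Now (2.8) and (A.2) give (2.9). ∎
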